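# Singular supports and characteristic cycles on rigid analytic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the microlocal invariants of Zariski-constructible étale sheaves on smooth rigid analytic spaces of characteristic zero. We first show that such a sheaf is locally the pull-back of an algebraic constructible sheaf by a non-characteristic map.

We deduce that its singular support is a Zariski-closed Lagrangian cone, compatible with smooth pull-back and with analytification. This settles questions left open by Zhou. We then prove that this cone governs universal local acyclicity, and that it is the support of micro-hom.

We also construct the characteristic cycle. We prove the Milnor formula, and the index formula on every smooth proper rigid space, algebraic or not.

## 0. Introduction

A constructible sheaf on a complex manifold or on a smooth algebraic variety has two basic invariants on the cotangent bundle. Its singular support records the codirections in which it fails to be locally constant, and its characteristic cycle measures this failure. The theory is due to Kashiwara and Schapira [KS] for manifolds, and to Beilinson [Be] and Saito [Sa] for varieties. Our purpose is to establish its main theorems in rigid analytic geometry.

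We fix a complete, algebraically closed, non-trivially valued non-Archimedean field $K$ of characteristic zero, a prime $\ell$ different from its residue characteristic, and a finite field $\Lambda$ of characteristic $\ell$. A *sheaf* on a rigid space over $K$ will mean a bounded Zariski-constructible complex of $\Lambda$-modules, in the sense of Bhatt and Hansen [BH].

### 0.1. The singular support

**0.1.1. Motivation.** Let $F$ be a sheaf on a smooth rigid space $X$. Zhou [Z1] has constructed its vanishing cycles $\phi_f(F)$ with respect to an analytic function $f$. Consider the covectors $df(x)$, where $x\in X(K)$ and $f$ is a function near $x$ with $f(x)=0$ and $\phi_f(F)_x\neq0$. We define $SS(F)$ to be the closure of this set in the adic space $T^*X$.

The study of singular supports in this setting was begun by Zhou [Z2, Theorem 1.2]. He computes them for local systems extended across a normal crossings divisor, and proves the inclusions
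$$u^\circ SS(F)\subset SS(u^*F),\qquad SS(G)^{\rm an}\subset SS(G^{\rm an})$$
for $u$ smooth and $G$ algebraic. He expects that the singular support is Zariski-closed and that these inclusions are equalities [Z2, Remark 1.3]. He leaves characteristic cycles for future work.

We call a morphism $u\colon W\to X$ of smooth spaces *non-characteristic* for $F$ if no non-zero covector of $SS(F)$ pulls back to zero. We then write $u^\circ SS(F)$ for the set of pull-backs of covectors of $SS(F)$.

**0.1.2. Theorem.** *Let $F$ be a sheaf on a smooth rigid space $X$.*

1. *The set $SS(F)$ is a Zariski-closed Lagrangian cone in $T^*X$.*
2. *For every function $f$ on $X$, the support of $\phi_f(F)$ is $\{x\in f^{-1}(0): df(x)\in SS(F)\}$.*
3. *If $u$ is non-characteristic for $F$, for instance smooth, then $SS(u^*F)=u^\circ SS(F)$.*
4. *If $G$ is a constructible complex on a smooth variety, then $SS(G^{\rm an})=SS(G)^{\rm an}$.*

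The next theorem shows that the other customary definitions, by local acyclicity and by micro-hom, give the same cone.

**0.1.3. Theorem.** *Let $F$ and $F'$ be sheaves on a smooth rigid space $X$.*

1. *Let $f\colon X\to Y$ be a morphism with $Y$ smooth. Then $F$ is universally locally acyclic over $Y$, in the sense of [FS], if and only if no non-zero covector of $Y$ pulls back into $SS(F)$.*
2. *For every smooth Zariski-closed subspace $Z\subset X$, one has $\operatorname{Supp}\mu_Z(F)=SS(F)\cap T^*_ZX$. Moreover,*
$$\operatorname{Supp}\mu hom(F,F')=SS(F)\cap SS(F').$$

### 0.2. The characteristic cycle

We use Saito's signs, so that the constant sheaf has characteristic cycle $(-1)^{\dim X}$ times the zero section $0_X$.

**0.2.1. Theorem (Milnor formula).** *Let $F$ be a sheaf on a smooth rigid space $X$. There is a unique locally finite $\mathbf Z$-linear combination $CC(F)$ of the irreducible components of $SS(F)$ such that*
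$$-\chi(\phi_f(F)_x)=(CC(F),df)_x$$
*whenever $f(x)=0$ and $x$ is isolated in $df^{-1}(SS(F))$. It depends only on the function $x\mapsto\chi(F_x)$, and does so additively. It commutes with analytification and with non-characteristic pull-back. If $F$ is perverse, it is effective with support $SS(F)$.*

**0.2.2. Theorem (index formula).** *If $X$ is smooth and proper, then*
$$\chi(X,F)=(CC(F),0_X).$$

The intersection number is defined in étale cohomology (5.1.2). As an application, perverse sheaves on abeloid varieties have non-negative Euler characteristic (5.3.3).

### 0.3. About the proofs

**0.3.1. The obstacles.** The existing proofs do not carry over, for three reasons.

1. The microlocal Morse lemma fails in rigid geometry [Z2].
2. Analytic germs need not be algebraic. By theorems of Hansen and Popescu, a sheaf on a smooth affinoid is still pulled back from a smooth variety $S$, usually of larger dimension. But vanishing cycles do not commute with arbitrary pull-backs.
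3. Saito's proof of the index formula uses pencils, and a proper rigid space may have no non-constant meromorphic function.

The following result removes the first two obstacles.

**0.3.2. Theorem.** *Every sheaf on a smooth affinoid space $X$ is isomorphic to $h^*G^{\rm an}$, where $G$ is a constructible complex on a smooth variety $S$ and $h\colon X\to S^{\rm an}$ is non-characteristic for the cone $SS(G)$.*

The reason is simple. Regularity of a scheme over $\mathcal O(X)$ is a Jacobian condition. Once the equations have been descended to $S$, the same condition says that $X$ is transversal to the descended scheme. Transversality is a first-order condition, so we may then replace $X$ by an algebraic subvariety of $S$ tangent to it.

For the third obstacle, we combine this local description with the Lefschetz formula and Brauer theory.

### 0.4. Relation with earlier work

The comparison of analytic germs with algebraic ones by approximation goes back to Mostowski [Mo]; see also [BPR]. The algebraic forms of our results are inputs to the proofs. In particular, Theorem 0.1.2(2) over $\mathbf C$ is due to Massey [Ma].

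For schemes over a perfect field, Saito, Xiong and Yang [SXY] have recently identified the singular support with the support of micro-hom. Abe and Yu [AY] prove that Zariski-constructible sheaves are dualisable over a point, which contains the case $\dim Y=0$ of Theorem 0.1.3(1). The criterion for local acyclicity on $X\times_YX$ comes from [LZ] and [FS], and the Brauer-theoretic argument of 5.2.2 is Deligne's [Il].

We do not treat ground fields of positive characteristic, coefficients of characteristic equal to the residue characteristic, or the criterion for local acyclicity along arcs proposed in [Z1].

## 1. Background material

This section fixes the notation and collects the known results that we need.

### 1.1. Sheaves

**1.1.1. Conventions.** Rigid spaces are adic spaces locally of finite type over $K$. Smooth spaces are assumed equidimensional. Unless otherwise stated, "point" means $K$-point and "closed" means Zariski-closed. A sheaf on a noetherian scheme is an object of $D^b_c(-,\Lambda)$. All functors are derived. The support of a sheaf is the closure of the locus of non-zero stalks. We put $F^\vee=\mathcal Hom(F,\Lambda)$ and $\chi_F(x)=\chi(F_x)$.

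**1.1.2. Analytification.** Let $\mathcal Y$ be a scheme of finite type over an affinoid algebra $A$. It is excellent and Jacobson. Its closed points are the points of $\mathcal Y^{\rm an}$, with the same completed local rings, and analytification preserves dimensions and irreducible components [Du, §§2.1, 2.7]. Resolution of singularities holds for such schemes, and functorially for rigid spaces [Te].

Analytification of sheaves commutes with inverse images, direct images, extension by zero, $\otimes$ and $\mathcal Hom$. For $\mathcal Y=\operatorname{Spec}A$, it is an equivalence onto the category of sheaves on $\operatorname{Spa}A$. See [Hu, §§3.7–3.8], [Ha] and [BH, §3]; the passage from $\mathbf F_\ell$ to its finite extension $\Lambda$ is formal. We often omit the superscript "an".

**1.1.3. Vanishing cycles.** Let $f$ be a function on a scheme or rigid space. Write $i$ and $j$ for the inclusions of $\{f=0\}$ and $\{f\ne0\}$. Let $L_N$ be the direct image of $\Lambda$ by the $N$-th power map of $\mathbf G_m$. Then
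$$\psi_f(F)=\varinjlim_N i^*j_*(j^*F\otimes f^*L_N),\qquad \phi_f(F)=\operatorname{Cone}\bigl(i^*F\to\psi_f(F)\bigr).$$
These are the usual functors on varieties, and those of [Z1] on rigid spaces. In both settings they preserve constructibility and are perverse t-exact after a shift by $[-1]$. By 1.1.2, they commute with analytification.

**1.1.4. Microlocalisation.** Let $Z\subset X$ be smooth and closed, given locally as the zero fibre of a smooth map $t\colon X\to\mathbf A^c$. The deformation to the normal bundle is
$$\widetilde X=\{(x,v,\tau)\in X\times\mathbf A^c\times\mathbf A^1: t(x)=\tau v\},\qquad p\colon\widetilde X\to X.$$
The specialisation $\nu_Z(F)=\psi_\tau(p^*F)$ is a monodromic sheaf on $T_ZX$. The microlocalisation $\mu_Z(F)$ is its Fourier transform
$$q'_!\bigl(q^*\nu_Z(F)\otimes\langle\,,\rangle^*B\bigr)$$
on $T^*_ZX$. Here $q,q'$ are the projections of $T_ZX\times_ZT^*_ZX$, and $B$ is the direct image of $\Lambda$ from $\mathbf A^1\setminus\{1\}$ to $\mathbf A^1$ ([Wa], [Z2]). Finally,
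$$\mu hom(F,F')=\mu_\Delta\,\mathcal Hom(p_2^*F,p_1^!F'),$$
where $\Delta$ is the diagonal of $X\times X$. We ignore shifts and twists, which do not affect supports. The Fourier transform commutes with analytification and with base change on $Z$.

### 1.2. Cones

**1.2.1.** What follows applies to smooth varieties and to smooth rigid spaces. A *cone* is a closed $\mathbf G_m$-stable subset of a cotangent bundle. A morphism $u\colon W\to X$ gives maps
$$T^*W\xleftarrow{\ u_1\ }W\times_XT^*X\xrightarrow{\ u_2\ }T^*X.$$
It is *non-characteristic* for a cone $C$ at $w$ if $u^*\xi\ne0$ for every non-zero $\xi\in C_{u(w)}$. This condition is Zariski-open and depends only on the tangent map at $w$. If it holds everywhere, then $u_1$ is finite on $u_2^{-1}(C)$, and $u^\circ C=u_1(u_2^{-1}C)$ is a cone.

A composite $uv$ is non-characteristic for $C$ if and only if $u$ is so near the image of $v$ and $v$ is non-characteristic for $u^\circ C$. In that case $(uv)^\circ C=v^\circ u^\circ C$.

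**1.2.2.** A cone $C\subset T^*X$ is *isotropic* if the Liouville form $\lambda_X$ vanishes on its smooth locus. Then $\dim C\le\dim X$. By resolution and generic smoothness, $\lambda_X$ also pulls back to zero on every smooth space mapping to $C$. An isotropic cone of pure dimension $\dim X$ is *Lagrangian*.

Suppose that $C$ is Lagrangian and $u$ is non-characteristic for it. Every component of $u_2^{-1}(C)$ has dimension at least $\dim W$. Since $u_1^*\lambda_W=u_2^*\lambda_X$, its finite image $u^\circ C$ is isotropic. Hence both sets have pure dimension $\dim W$, and $u^\circ C$ is Lagrangian.

We can therefore define, with the usual intersection multiplicities,
$$u^\bullet[C]=(-1)^{\dim X-\dim W}\,u_{1*}u_2^*[C].$$
Up to sign, this is the top-dimensional cycle of the coherent complex $Ru_{1*}Lu_2^*\mathcal O_C$. Base change gives $(uv)^\bullet=v^\bullet u^\bullet$.

### 1.3. The algebraic theory

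**1.3.1.** Let $G,G'$ be sheaves on smooth varieties. We use the following facts.

* **(A1)** The cone $SS(G)$ is Lagrangian. It is the union of the singular supports of the perverse constituents of $G$; in particular it satisfies the triangle inequality. One has $SS(G^\vee)=SS(G)$ and $SS(G\boxtimes G')=SS(G)\times SS(G')$. If $g(s)=0$ and $dg(s)\notin SS(G)$, then $\phi_g(G)$ vanishes near $s$.
* **(A2)** The cycle $CC(G)$ is supported on $SS(G)$ and satisfies the Milnor formula. It depends only on $\chi_G$, additively. If $G$ is perverse, it is effective with support $SS(G)$.
* **(A3)** If $u$ is non-characteristic for $G$, then $SS(u^*G)=u^\circ SS(G)$ and $CC(u^*G)=u^\bullet CC(G)$. The canonical maps $u^*G\otimes u^!\Lambda\to u^!G$ and $u^*(G^\vee)\to(u^*G)^\vee$ are isomorphisms.
* **(A4)** If $SS(G)\cap SS(G')$ lies in the zero section, then $G^\vee\otimes G'\to\mathcal Hom(G,G')$ is an isomorphism.
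* **(A5)** If $\pi\colon Y\to S$ is proper and $Y$ is smooth, then $SS(\pi_*\Lambda)\subset\pi_2(\pi_1^{-1}(0_Y))$ and $CC(\pi_*\Lambda)=(-1)^{\dim Y}\pi_{2*}\pi_1^![0_Y]$, where $\pi_1^!$ is the refined Gysin map.

References are [KS, §§5.4, 8.5, 8.6, 9.4, 9.7, 10.3], [Be], [Sa, §§5, 7, 8] and, for (A5), also [Ke]. Statements over $\mathbf C$ transfer to $K$ by the Lefschetz principle. The étale and topological theories are compared in [Ra].

We record three consequences in the form in which we shall use them.

**1.3.2. Lemma.** *Let $g$ be a function on a smooth variety $S$, and let $j$ be the inclusion of $\{g\neq0\}$. If a morphism $u\colon S'\to S$ of smooth varieties is non-characteristic for $j_!j^*G$, then $u^*\psi_g(G)\to\psi_{gu}(u^*G)$ is an isomorphism. The same holds for $\phi$.*

*Proof.* Put $M=j^*G\otimes g^*L_N$. We claim that $SS(j_*M)=SS(j_!j^*G)$. As $j$ is affine, $j_!$ and $j_*$ are t-exact, so we may assume that both sheaves are perverse. The stalks of $j_*M$ along $\{g=0\}$ have Euler characteristic zero, being fibres of an endomorphism of the stalks of $\psi_g(M)$. Thus $\chi_{j_*M}=N\chi_{j_!j^*G}$, and (A2) gives the claim.

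Hence $u$ is non-characteristic for $j_*M$, and its restriction is so for $M$. By (A3), the base change map $u^*j_*M\to j_*u^*M$, tensored with the invertible sheaf $u^!\Lambda$, becomes the isomorphism $u^!j_*M\simeq j_*u^!M$. It remains to pass to the limit over $N$. ∎

**1.3.3. Lemma** (Massey [Ma]). *The support of $\phi_g(G)$ is $\Sigma=\{s\in g^{-1}(0):dg(s)\in SS(G)\}$.*

*Proof.* By (A1), it suffices to show that $\Sigma=\emptyset$ when $S$ is affine and $\phi_g(G)=0$. By t-exactness, we may assume that $G$ is perverse. We argue by induction on $\dim S$.

Suppose that $\dim\Sigma>0$. A general hyperplane section $H$ is smooth and meets $\Sigma$. A dimension count shows that it is non-characteristic for $G$ and for $j_!j^*G$. Then $\phi_g(G|_H)=0$ by 1.3.2, whereas $d(g|_H)$ meets $SS(G|_H)$ over $H\cap\Sigma$ by (A3). This contradicts the induction hypothesis.

So $\Sigma$ is finite. By isotropy, $g$ is locally constant on $dg^{-1}(SS(G))$, so the points of $\Sigma$ are isolated in that set. At such a point, (A2) gives $-\chi(\phi_g(G)_s)>0$. Therefore $\Sigma$ is empty. ∎

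**1.3.4. Lemma.** *For $Z\subset S$ smooth and closed, $\operatorname{Supp}\mu_Z(G)=SS(G)\cap T^*_ZS$.*

*Proof.* We may work over $\mathbf C$. The stalk at $\xi$ of the Fourier transform of a monodromic sheaf is its compactly supported cohomology on $\{\operatorname{Re}\xi\le0\}$. So $\mu_Z(G)$ has the same support as Sato's microlocalisation.

Identify $T^*(T_ZS)$ and $T^*(T^*_ZS)$ with the normal bundle of $T^*_ZS$ in $T^*S$. By [Gi, §7] (see also [Sab]), $CC(\nu_ZG)$ is the specialisation of $CC(G)$ to the normal cone along $T^*_ZS$. This is a statement about constructible functions, so the coefficient field is irrelevant.

Since $\nu_Z$ is t-exact, (A1) and (A2) show that $SS(\nu_ZG)$ is the normal cone of $SS(G)$ along $T^*_ZS$. By [KS, Theorem 5.5.5], this is also the singular support of the microlocalisation. Its base is $SS(G)\cap T^*_ZS$. ∎

## 2. Algebraic models

We prove Theorem 0.3.2, in a slightly more general form which also applies to the deformation to the normal bundle. We then describe the two ways in which it will be used: passage to the limit, and restriction to algebraic slices.

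### 2.1. Models are eventually non-characteristic

**2.1.1.** Let $R$ be a regular algebra of finite type over an affinoid algebra. Put $\mathcal W=\operatorname{Spec}R$ and $W=\mathcal W^{\rm an}$. A *system of models* is a presentation $\mathcal W=\varprojlim S_\alpha$ as a cofiltered limit of affine $K$-schemes of finite type, each smooth along the image of $\mathcal W$. Such a system exists by Popescu's theorem [Po]: the regular homomorphism $K\to R$ is a filtered colimit of smooth $K$-algebras.

We write $h_\alpha$ both for $\mathcal W\to S_\alpha$ and for $W\to S_\alpha^{\rm an}$. An open subset of $S_\alpha$ containing $h_\alpha(W(K))$ contains $h_\alpha(\mathcal W)$. We say that a property holds *near $W$* if it holds on such a subset.

Sheaves on $\mathcal W$, and morphisms between them, descend to some $S_\alpha$. Any two descents become isomorphic further along the system. If $G_\alpha$ is a sheaf on $S_\alpha$, we write $G_\beta$ for its pull-back to $S_\beta$, and similarly for other data.

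**2.1.2. Theorem.** *Let $\mathcal G$ be a sheaf on $\mathcal W$ and $G_\alpha$ a descent of it. For all sufficiently large $\beta$, the map $h_\beta\colon W\to S_\beta^{\rm an}$ is non-characteristic for $SS(G_\beta)$.*

*Proof.* The assertion does not depend on the descent. By (A1), the sheaves which satisfy it form a triangulated subcategory $\mathcal T$ closed under direct summands.

*Direct images of constant sheaves.* Let $\pi\colon\mathcal Y\to\mathcal W$ be proper, with $\mathcal Y$ regular. We show that $\pi_*\Lambda\in\mathcal T$.

By regularity, $\mathcal Y$ has a finite open covering with the following property. Each member is the zero scheme, in an open subset of some $\mathbf A^N_{\mathcal W}$, of functions $e=(e_1,\dots,e_c)$ whose differentials are independent at all its points. Descend $\pi$, this covering and these presentations to some $S_\alpha$, with $\pi_\alpha\colon Y_\alpha\to S_\alpha$ proper. By proper base change, we may take $G_\beta=\pi_{\beta*}\Lambda$ for $\beta\ge\alpha$.

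Fix $\beta\geq\alpha$ and $x\in W(K)$, and put $s=h_\beta(x)$. The fibre of $Y_\beta$ over $s$ is the fibre of $\mathcal Y$ over $x$. Let $y$ be one of its points. The composite
$$T_xW\oplus K^N\xrightarrow{\ dh_\beta\oplus1\ }T_sS_\beta\oplus K^N\xrightarrow{\ de_\beta\ }K^c$$
is $de$, hence is surjective. In particular $de_\beta$ is surjective, so $Y_\beta$ is smooth at $y$. Moreover, for $v\in T_sS_\beta$ there are $w\in T_xW$ and $a\in K^N$ with $de_\beta(v-dh_\beta(w),a)=0$. This means that
$$dh_\beta(T_xW)+d\pi_\beta(T_yY_\beta)=T_sS_\beta. \tag{a}$$

By properness, $Y_\beta$ is smooth above a neighbourhood of $s$. By (A5), a covector of $SS(G_\beta)$ at $s$ annihilates $d\pi_\beta(T_yY_\beta)$ for some $y$. If it also annihilates $dh_\beta(T_xW)$, it is zero by (a). Thus $\pi_*\Lambda\in\mathcal T$.

*The general case.* By noetherian induction on the support, it suffices to treat $j_!L$. Here $j\colon\mathcal U\to\mathcal W$ is a connected regular locally closed subscheme, $L$ is a local system on $\mathcal U$, and all sheaves supported on $\overline{\mathcal U}\setminus\mathcal U$ belong to $\mathcal T$.

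Let $\rho\colon\mathcal V\to\mathcal U$ be the finite étale cover corresponding to an $\ell$-Sylow subgroup of the monodromy group. Its degree is prime to $\ell$, so $L$ is a summand of $\rho_*\rho^*L$. The sheaf $\rho^*L$ is an iterated extension of copies of $\Lambda$. We are therefore reduced to $j_!\rho_*\Lambda$.

Let $\mathcal Y$ be a resolution of the normalisation of $\overline{\mathcal U}$ in $\mathcal V$ which does not modify $\mathcal V$, and let $\pi\colon\mathcal Y\to\mathcal W$ be the resulting proper map. The cone of $j_!\rho_*\Lambda\to\pi_*\Lambda$ is supported on $\overline{\mathcal U}\setminus\mathcal U$. Hence $j_!\rho_*\Lambda\in\mathcal T$. ∎

Theorem 0.3.2 follows from 1.1.2 and 2.1.2.

### 2.2. Base change and algebraic slices

**2.2.1. Proposition.** *Let $h\colon X\to S^{\rm an}$ be a morphism from a smooth rigid space to a smooth variety, and let $G$ be a sheaf on $S$.*

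1. *Let $g$ be a function on $S$, and let $j$ be the inclusion of $\{g\ne0\}$. If $h$ is non-characteristic for $SS(j_!j^*G)$, then $h^*\psi_g(G)\simeq\psi_{gh}(h^*G)$, and likewise for $\phi$.*
2. *If $h$ is non-characteristic for $SS(G)$, then $h^*(G^\vee)\simeq(h^*G)^\vee$.*

*Proof.* We must show that the canonical maps are isomorphisms, which is a local question. So let $X=\operatorname{Spa}A$ and let $S$ be affine. Choose a system of models of $\operatorname{Spec}A$. For large $\beta$, the map $h$ factors compatibly as $u_\beta h_\beta$. By 1.2.1, $u_\beta$ satisfies near $X$ the same hypothesis as $h$.

Étale cohomology commutes with cofiltered limits of schemes with affine transition maps. On $\operatorname{Spec}A$ we therefore have
$$\psi_{gh}(h^*G)=\varinjlim_\beta h_\beta^*\psi_{gu_\beta}(u_\beta^*G),\qquad (h^*G)^\vee=\varinjlim_\beta h_\beta^*\bigl((u_\beta^*G)^\vee\bigr).$$
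In case (1), the first system is constant with value $h^*\psi_g(G)$, by 1.3.2. In case (2), the second is constant with value $h^*(G^\vee)$, by (A3). We conclude by analytification. ∎

**2.2.2. Algebraic slices.** Let $h\colon X\to S^{\rm an}$ have injective tangent map at $x$, and put $s=h(x)$. In a system of models of $X$, this holds for $h_\beta$ as soon as local coordinates at $x$ descend to $S_\beta$.

Choose étale coordinates $(z,w)$ on $S$, centred at $s$, such that $z$ restricts to coordinates on $X$. The formal germ of $X$ is then given by $w=\sigma(z)$ for a tuple $\sigma$ of power series. For $N\geq1$, let $\sigma_N$ be its Taylor polynomial of degree $N$. The *slice of order $N$* is the smooth algebraic subvariety $X_N=\{w=\sigma_N(z)\}$, defined near $s$.

We have $T_sX_N=T_xX$. So if $h$ is non-characteristic at $x$ for a cone $C$, then $X_N\to S$ is so near $s$, and the two pull-backs of $C$ have the same fibre at this point.

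## 3. The singular support and the characteristic cycle

We first compute vanishing cycles on an arbitrary non-characteristic model. The result is intrinsic to $X$, so independence of the model and gluing will be automatic.

### 3.1. The local computation

**3.1.1. Proposition.** *Let $G$ be a sheaf on a smooth variety $S$, and let $h\colon X\to S^{\rm an}$ be non-characteristic for $SS(G)$. Put $F=h^*G$ and $C=h^\circ SS(G)$. Let $f$ be a function on $X$ vanishing at a point $x$.*

1. *The point $x$ lies in $\operatorname{Supp}\phi_f(F)$ if and only if $df(x)\in C$.*
2. *If $x$ is isolated in $df^{-1}(C)$, then $-\chi(\phi_f(F)_x)=(h^\bullet CC(G),df)_x$.*

*Proof.* We may assume that $X=\operatorname{Spa}A$ and that $S$ is affine. If $x\notin\operatorname{Supp}\phi_f(F)$, we also shrink $X$ so that $\phi_f(F)=0$. Choose a system of models of $\operatorname{Spec}A$, and take $\alpha$ large enough for the following to hold:

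* $h$ factors through $S_\alpha$;
* $f$ descends to a function $g$ on $S_\alpha$;
* $h_\alpha$ has injective tangent map at $x$;
* $h_\alpha$ is non-characteristic for $SS(j_!j^*G_\alpha)$, where $G_\alpha$ is the pull-back of $G$ and $j$ is the inclusion of $\{g\neq0\}$.

The last condition comes from 2.1.2, since $j_!$ commutes with base change. By (A3) and transitivity, $h_\alpha$ is non-characteristic for $SS(G_\alpha)$, and
$$C=h_\alpha^\circ SS(G_\alpha),\qquad h^\bullet CC(G)=h_\alpha^\bullet CC(G_\alpha).$$
Put $s=h_\alpha(x)$. By 2.2.1,
$$\phi_f(F)=h_\alpha^*\phi_g(G_\alpha). \tag{b}$$

Let us prove (1). If $df(x)\notin C$, then $dg(s)\notin SS(G_\alpha)$. So $\phi_f(F)$ vanishes near $x$, by (A1) and (b).

Conversely, suppose that $\phi_f(F)=0$. By (b), the constructible sheaf $\phi_g(G_\alpha)$ pulls back to zero on $\operatorname{Spec}A$, hence already on some $S_\beta$. Let $X_1\subset S_\beta$ be the slice of order one at $s'=h_\beta(x)$, and let $u\colon X_1\to S_\alpha$ be the natural map. Its tangent map at $s'$ is that of $h_\alpha$ at $x$. After shrinking $X_1$, it is therefore non-characteristic for $G_\alpha$ and $j_!j^*G_\alpha$. By 1.3.2,
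$$\phi_{gu}(u^*G_\alpha)=u^*\phi_g(G_\alpha)=0.$$
By 1.3.3 and (A3), $d(gu)(s')$ does not belong to $u^\circ SS(G_\alpha)$. Under $T^*_{s'}X_1=T^*_xX$, this says that $df(x)\notin C$.

Let us prove (2). Let $X_N\subset S_\alpha$ now be the slice of order $N$. By (b) and 1.3.2,
$$\phi_f(F)_x=\phi_g(G_\alpha)_s=\phi_g(G_\alpha|_{X_N})_s.$$
By the algebraic Milnor formula, it suffices to show that for large $N$ the point $s$ is an isolated characteristic point of $g|_{X_N}$, with the same intersection number as $f$ at $x$.

Use the coordinates of 2.2.2, with dual coordinates $(\zeta,\omega)$. Along the fibre over $s$, the covectors based on $X$ which restrict to $df$ form a smooth formal subspace $L\subset T^*S_\alpha$. It is given by the $\dim S_\alpha$ equations
$$w=\sigma(z),\qquad \zeta+\omega\,\frac{\partial\sigma}{\partial z}=\frac{\partial}{\partial z}\,g(z,\sigma(z)). \tag{c}$$
The projection formula gives
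$$(h_\alpha^\bullet CC(G_\alpha),df)_x=(-1)^{\dim S_\alpha-\dim X}\sum_\eta(CC(G_\alpha),L)_\eta,$$
where $\eta$ runs through the finitely many covectors in $SS(G_\alpha)_s$ which restrict to $df(x)$.

Let $D$ be a component of $SS(G_\alpha)$ through such an $\eta$, and let $\mathfrak m$ be the maximal ideal of $\widehat{\mathcal O}_{D,\eta}$. Since $x$ is isolated, the equations (c) generate an $\mathfrak m$-primary ideal $I$. Its Samuel multiplicity is $(D,L)_\eta$.

Replacing $\sigma$ by $\sigma_N$ leaves the set of covectors $\eta$ unchanged, and changes the equations by elements of $\mathfrak m^N$. Once $\mathfrak m^N\subset\mathfrak mI$, the new equations still generate $I$, by Nakayama's lemma. For large $N$ the intersections are thus still isolated, and have the same multiplicities. ∎

**3.1.2. Corollary.** *In the situation of 3.1.1, one has $SS(F)=C$.*

*Proof.* The inclusion $SS(F)\subset C$ follows from 3.1.1(1).

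Let $\xi\in T^*_xX$ be a smooth point of the Lagrangian cone $C$. Choose $f$, quadratic in local coordinates, such that $f(x)=0$, $df(x)=\xi$, and the graph of $df$ is transversal to $C$ at $\xi$. This is possible because graphs of symmetric forms are dense in the Lagrangian Grassmannian. By 3.1.1(1), $x$ is an isolated point of the support of $\phi_f(F)$. Hence $\phi_f(F)_x\neq0$, and $\xi\in SS(F)$.

The smooth $K$-points of $C$ are dense in $C$ for the adic topology, so $C\subset SS(F)$. ∎

### 3.2. The main local theorems

**3.2.1. Proof of Theorem 0.1.2.** Assertions (1) and (2) are local. They follow from 0.3.2, 1.2.2, 3.1.1 and 3.1.2.

For (3), write locally $F=h^*G$ with $h$ non-characteristic. Then $hu$ is non-characteristic for $SS(G)$, and 3.1.2 gives
$$SS(u^*F)=(hu)^\circ SS(G)=u^\circ SS(F).$$
Assertion (4) is 3.1.2 with $h$ the identity. ∎

**3.2.2.** A product of non-characteristic models is a non-characteristic model of the exterior product. So (A1), 2.2.1(2) and 3.1.2 also give
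$$SS(F\boxtimes F')=SS(F)\times SS(F'),\qquad SS(F^\vee)=SS(F).$$

**3.2.3. Proof of Theorem 0.2.1.** Take a transversal test function $f$ as in the proof of 3.1.2. The Milnor formula forces the multiplicity of $CC(F)$ at $\xi$ to be $-\chi(\phi_f(F)_x)$. This proves uniqueness, on $X$ and on its open subspaces.

Locally, $h^\bullet CC(G)$ satisfies the formula, by 3.1.1(2). These cycles glue by uniqueness. Compatibility with analytification and the formula $CC(u^*F)=u^\bullet CC(F)$ follow as in 3.2.1.

Let $F$ and $F'$ be sheaves on an affinoid, with descents $G_\beta$ and $G'_\beta$. If $\chi_F=\chi_{F'}$, the constructible set where $\chi_{G_\beta}\neq\chi_{G'_\beta}$ has empty inverse image in $\operatorname{Spec}A$. It is therefore empty for large $\beta$, and $CC(F)=CC(F')$ by (A2). Additivity also follows from (A2).

If $F$ is perverse and $f$ is a transversal test function, then near $x$ the sheaf $\phi_f(F)[-1]$ is perverse, non-zero and supported at $x$. The corresponding multiplicity is thus positive. ∎

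## 4. Local acyclicity and micro-hom

We now prove Theorem 0.1.3. Both of its assertions use the following analogue of (A4).

### 4.1. Universal local acyclicity

**4.1.1. Lemma.** *Let $F,F'$ be sheaves on a smooth rigid space $X$ such that $SS(F)\cap SS(F')\subset0_X$. Then $F^\vee\otimes F'\to\mathcal Hom(F,F')$ is an isomorphism.*

*Proof.* Assume that $X$ is affinoid, and choose descents $G_\beta$ and $G'_\beta$. For large $\beta$, the map $h_\beta$ is non-characteristic for both. A non-zero covector in $SS(G_\beta)\cap SS(G'_\beta)$ above a point of $h_\beta(X)$ would pull back to a non-zero covector in $SS(F)\cap SS(F')$. So the hypothesis of (A4) holds near $X$. We conclude by passing to the limit and analytifying, as in 2.2.1. ∎

**4.1.2.** We recall three facts from [FS, §IV.2], writing ULA for "universally locally acyclic". Let $q_1,q_2$ be the projections of $X\times_YX$, and put $D_fF=\mathcal Hom(F,f^!\Lambda)$.

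1. The sheaf $F$ is ULA over $Y$ if and only if $q_1^*D_fF\otimes q_2^*F\to\mathcal Hom(q_1^*F,q_2^!F)$ is an isomorphism.
2. In that case $F\otimes f^*M\simeq\mathcal Hom(D_fF,f^!M)$ for every $M$ on $Y$.
3. The property is local on $X$ and $Y$, and is preserved by composing $f$ with a smooth morphism $Y\to Y'$.

**4.1.3. Proof of Theorem 0.1.3(1).** Assume that no non-zero covector of $Y$ pulls back into $SS(F)$. The cone $SS(F)$ contains the zero covectors over $\operatorname{Supp}F$, by 0.1.2(2) applied to the zero function. Hence $f$ is smooth near $\operatorname{Supp}F$, and we may assume that it is smooth.

Up to a twist by the invertible sheaf $q_1^*f^!\Lambda$, the map in 4.1.2(1) is then
$$(q_1^*F)^\vee\otimes q_2^*F\longrightarrow\mathcal Hom(q_1^*F,q_2^*F).$$
We have $SS(q_i^*F)=q_i^\circ SS(F)$. An equality $q_1^*\xi_1=q_2^*\xi_2$ of covectors on $X\times_YX$ forces $\xi_1$ and $\xi_2$ to come from one covector of $Y$. If $\xi_1\in SS(F)$, that covector is zero. So Lemma 4.1.1 applies, and $F$ is ULA.

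Conversely, assume that $F$ is ULA. Let $\eta$ be a non-zero covector at $f(x)$. Choose a smooth function $t$ near $f(x)$ which vanishes there and has differential $\eta$. Then $F$ is ULA for $g=tf$. Let $j$ denote the inclusion of $\mathbf G_m$ in $\mathbf A^1$, and also its base change. By 4.1.2(2),
$$F\otimes g^*j_*L_N\simeq\mathcal Hom(D_gF,j_*g^!L_N).$$
The right-hand side is in the essential image of $j_*$. Therefore the adjunction map
$$F\otimes g^*j_*L_N\longrightarrow j_*(j^*F\otimes g^*L_N)$$
is an isomorphism. Since $\varinjlim_N(j_*L_N)_0=\Lambda$, we get $\phi_g(F)=0$. By 0.1.2(2), $f^*\eta=dg(x)$ does not lie in $SS(F)$. ∎

**4.1.4. Corollary** (Beilinson's characterisation). *The set $SS(F)$ is the smallest cone $C$ with the following property. Whenever $X\xleftarrow{u}W\xrightarrow{f}Y$ are morphisms of smooth spaces, $u$ is non-characteristic for $C$, and no non-zero covector of $Y$ pulls back into $u^\circ C$, the sheaf $u^*F$ is ULA over $Y$.*

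*Proof.* The cone $SS(F)$ has this property by 0.1.2(3) and 4.1.3. If $C$ has it and $df(x)\notin C$, then $F$ is ULA for $f$ near $x$, so $df(x)\notin SS(F)$. ∎

### 4.2. The support of the microlocalisation

**4.2.1. Proof of Theorem 0.1.3(2).** We may assume that $X=\operatorname{Spa}A$ and that $Z$ is the zero fibre of a smooth map $t\colon X\to\mathbf A^c$. Choose a system of models to which $F$ and $t$ descend. The descended map $t$ is smooth near $X$; let $Z_\beta$ be its zero fibre.

The schemes $\widetilde S_\beta$ defined by the equations of 1.1.4 form a system of models of the corresponding regular $A$-scheme. By 2.1.2, we can fix $\alpha$ such that $h_\alpha$ is non-characteristic for $SS(G_\alpha)$ and $\widetilde h_\alpha$ is non-characteristic for $SS(j_!j^*p^*G_\alpha)$. Here $j$ is the inclusion of $\{\tau\neq0\}$.

Proposition 2.2.1, followed by the Fourier transform, gives
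$$\mu_Z(F)=h_\alpha^*\mu_{Z_\alpha}(G_\alpha)$$
on $Z\times\mathbf A^c$. By 1.3.4 and 3.1.2, its support is contained in $SS(F)$.

Conversely, let $\xi\in T^*_ZX$ lie over $x$ and outside this support. For large $\beta$, the pull-back of $\mu_{Z_\alpha}(G_\alpha)$ to $Z_\beta\times\mathbf A^c$ vanishes near the image of $\xi$. Let $X_1\subset S_\beta$ be the slice of order one at $s'=h_\beta(x)$. Let $u\colon X_1\to S_\alpha$ be the natural map, and put $Z_1=u^{-1}(Z_\alpha)$.

The tangent space of $\widetilde X$ at $(x,v,0)$ is defined by $dt(\dot x)=\dot\tau v$. It follows that $\widetilde u$ at $(s',v,0)$ and $\widetilde h_\alpha$ at $(x,v,0)$ have the same tangent map. The locus in $Z_1\times\mathbf A^c$ where $\widetilde u$ is characteristic for $j_!j^*p^*G_\alpha$ is closed and $\mathbf G_m$-stable, and it misses the fibre over $s'$. It becomes empty after shrinking $X_1$.

By 1.3.2, $\mu_{Z_1}(u^*G_\alpha)=u^*\mu_{Z_\alpha}(G_\alpha)$, and this vanishes near $\xi$. By 1.3.4, $\xi$ is not in the fibre of $SS(u^*G_\alpha)$ at $s'$, which is $SS(F)_x$. This proves the first equality.

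For the second, Lemma 4.1.1 identifies $\mathcal Hom(p_2^*F,p_1^!F')$ with $F'\boxtimes F^\vee$, up to shift and twist. Its singular support is $SS(F')\times SS(F)$ by 3.2.2. We apply the first equality to the diagonal, noting that cones are stable under $-1$. ∎

## 5. The index formula

We show that both sides of the formula depend only on the function $\chi_F$. This reduces us to the direct image of the constant sheaf on a resolution. Its characteristic cycle can be computed on algebraic models, and its degree is given by the Gauss–Bonnet formula.

### 5.1. Reminders on cycle classes

**5.1.1.** Unless otherwise stated, cohomology in this section has coefficients in $\mathbf Z/\ell^r$. Tate twists are trivialised, and all spaces are separated and taut. We use finiteness for proper spaces, the Künneth formula, purity and Poincaré duality ([Ber], [Hu]); see [LRZ] for an account with cycle classes and traces.

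If $u\colon M\to M'$ is a morphism of smooth spaces which is proper on a closed subset $C$, these theorems give Gysin maps
$$u_*\colon H^i_C(M)\to H^{i+2(\dim M'-\dim M)}_{u(C)}(M').$$
They are functorial, satisfy the projection formula, and commute with transversal base change and with analytification.

One has $H^i_C(M)=0$ for $i<2\operatorname{codim}C$. So if $\operatorname{codim}C\geq c$, an equality in $H^{2c}_C(M)$ can be checked locally, and away from any closed subset of codimension greater than $c$.

The class $\operatorname{cl}(C)$ of an irreducible closed subset is the image of $1$ under the Gysin map of a resolution of $C$. It commutes with proper push-forward, as one checks over a dense open subset of the image.

It also commutes with pull-back by $u$ when $u^{-1}(C)$ has the codimension of $C$. Indeed, the smooth case is base change. Using the graph of $u$ and working locally, we are left with a smooth divisor $\{t=0\}$ not containing $C$. Its class is the Kummer class of $t$, which pulls back to the class of $\operatorname{div}(t)$ on a resolution of $C$. The projection formula concludes.

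**5.1.2.** For $X$ smooth and proper of dimension $n$, and an $n$-cycle $C$ on $T^*X$, we set
$$(C,0_X)=\int_X0_X^*\operatorname{cl}(C)\in\varprojlim_r\mathbf Z/\ell^r=\mathbf Z_\ell.$$
The Euler class $e(E)$ of a vector bundle is the restriction to the zero section of the class of the zero section. It is the top Chern class, so $e(E^*)=(-1)^{\operatorname{rk}E}e(E)$.

### 5.2. Euler characteristics

For a proper rigid space $Y$, the complex $R\Gamma(Y,\mathbf Z_\ell)$ is perfect. Its Euler characteristic $\chi(Y)$ can thus be computed with coefficients in $\Lambda$ or in $\mathbf Q_\ell$.

**5.2.1. Lemma.** *Let $Y$ be a proper rigid space.*

1. *If $Y$ is smooth, then $\chi(Y)=\int_Ye(TY)$.*
2. *If $\sigma$ is an automorphism of finite order, its alternating trace on $H^*(Y,\mathbf Q_\ell)$ is $\chi(Y^\sigma)$.*

*Proof.* Suppose first that $Y$ is smooth. By Poincaré duality and the Künneth formula, the trace is $\int_Y\gamma^*\operatorname{cl}(\Delta)$, where $\gamma$ is the graph of $\sigma$. The components of $Y^\sigma$ are smooth. Along them, $TY=N\oplus TY^\sigma$, and $1-\sigma$ is invertible on the normal bundle $N$.

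The map $\gamma$ extends to the deformations to the normal bundles of $Y^\sigma$ and $\Delta$. The pull-back of $\operatorname{cl}(\Delta\times\mathbf A^1)$ is supported on $Y^\sigma\times\mathbf A^1$. By purity and homotopy invariance, it corresponds to a class on $Y^\sigma$, which can be computed on the fibre at $0$ as well as on the fibre at $1$. At $0$ the map is $1-\sigma\colon N\to N\oplus TY^\sigma$, so this class is $e(TY^\sigma)$. The trace is therefore $\int_{Y^\sigma}e(TY^\sigma)$. Taking $\sigma=1$ gives (1), and then (2) follows for smooth $Y$.

In general we may assume that $Y$ is reduced. Let $\widetilde Y\to Y$ be an equivariant resolution, $Y'$ the singular locus, and $\widetilde Y'$ its inverse image. Both sides of (2) are invariants $a$ satisfying
$$a(Y)-a(Y')=a(\widetilde Y)-a(\widetilde Y').$$
We conclude by induction on the dimension. ∎

**5.2.2. Lemma.** *If $X$ is proper, then $\chi(X,F)$ depends only on $\chi_F$.*

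*Proof.* By stratification, it suffices to show that
$$\chi(X,j_!L)=\operatorname{rk}(L)\,\chi(X,j_!\Lambda)$$
for a local system $L$ on a connected smooth locally closed subspace $j\colon U\to X$.

Let $\rho\colon V\to U$ be a finite Galois cover, with group $\Gamma$, which trivialises $L$. By the Riemann extension theorem [Ha, Theorem 1.6], it extends functorially to a finite cover $\overline V$ of the normalisation of $\overline U$. Put $\partial V=\overline V\setminus V$.

The stalks of $j_!\rho_*\mathbf Z/\ell^r$ are free over $\mathbf Z/\ell^r[\Gamma]$. By finiteness and the projection formula, $P=R\Gamma(\overline V,\partial V;\mathbf Z_\ell)$ is a perfect complex of $\mathbf Z_\ell[\Gamma]$-modules, and
$$R\Gamma(X,j_!L)=P\otimes_{\mathbf Z_\ell[\Gamma]}L_u$$
for a point $u$ of $U$.

An element $\sigma\neq1$ of $\Gamma$ has no fixed point on $V$. By 5.2.1, its trace on $P$ is $\chi(\overline V^\sigma)-\chi(\partial V^\sigma)=0$. Virtual projective $\mathbf Z_\ell[\Gamma]$-modules are determined by their characters [Se, §16.1]. Hence $|\Gamma|\,[P]=\operatorname{rk}(P)\,[\mathbf Z_\ell[\Gamma]]$, and
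$$\chi(X,j_!L)=\operatorname{rk}(L)\operatorname{rk}(P)/|\Gamma|.$$
The same formula applies to $\Lambda$ in place of $L$, which proves the lemma. ∎

### 5.3. End of the proof

Let $X$ be smooth of dimension $n$. For a proper morphism $\pi\colon Y\to X$ with $Y$ smooth, the cone $C_\pi=\pi_2(\pi_1^{-1}(0_Y))$ is isotropic, since $\pi_1^*\lambda_Y=\pi_2^*\lambda_X$. We put
$$\theta_\pi=\pi_{2*}\pi_1^*\operatorname{cl}(0_Y)\in H^{2n}_{C_\pi}(T^*X).$$

**5.3.1. Proposition.** *If $\pi\colon Y\to X$ is a resolution, by blowings-up, of an irreducible closed subset of $X$, then $\operatorname{cl}(CC(\pi_*\Lambda))=(-1)^{\dim Y}\theta_\pi$.*

*Proof.* As $C_\pi$ has codimension at least $n$, the assertion is local. Assume that $X=\operatorname{Spa}A$. Then $Y$ is the analytification of a regular projective $A$-scheme. By the proof of 2.1.2, after shrinking a model, we can write $Y=X\times_SY'$. Here $\pi'\colon Y'\to S$ is a proper morphism of smooth varieties, and $h\colon X\to S$ is transversal to it. Let $k\colon Y\to Y'$ be the projection. Consider the diagram
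$$\begin{array}{ccccc}
T^*Y'&\xleftarrow{\ \pi'_1\ }&Y'\times_ST^*S&\xrightarrow{\ \pi'_2\ }&T^*S\\
\uparrow{\scriptstyle k_2}&&\uparrow&&\uparrow{\scriptstyle h_2}\\
Y\times_{Y'}T^*Y'&\xleftarrow{\ a\ }&Y\times_ST^*S&\xrightarrow{\ b\ }&X\times_ST^*S\\
\downarrow{\scriptstyle k_1}&&\downarrow{\scriptstyle c}&&\downarrow{\scriptstyle h_1}\\
T^*Y&\xleftarrow{\ \pi_1\ }&Y\times_XT^*X&\xrightarrow{\ \pi_2\ }&T^*X.
\end{array}$$
The upper right square is cartesian and transversal. So is the lower left one, because of the exact sequence
$$0\to T^*S\to T^*X\oplus T^*Y'\to T^*Y\to0$$
of bundles on $Y$. Base change in these two squares gives, in cohomology with supports,
$$h_{1*}h_2^*\theta_{\pi'}=\pi_{2*}c_*a^*k_2^*\operatorname{cl}(0_{Y'})=\pi_{2*}\pi_1^*k_{1*}k_2^*\operatorname{cl}(0_{Y'})=\theta_\pi.$$

By (A5), $\operatorname{cl}(CC(\pi'_*\Lambda))=(-1)^{\dim Y'}\theta_{\pi'}$. By 3.2.3, $CC(\pi_*\Lambda)=h^\bullet CC(\pi'_*\Lambda)$. The result follows from 5.1.1 and the equality $\dim Y'-\dim Y=\dim S-\dim X$. ∎

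**5.3.2. Proof of Theorem 0.2.2.** By 0.2.1 and 5.2.2, both sides are additive functions of $\chi_F$. If $\pi\colon Y\to X$ resolves an irreducible closed subset $Z$, then $\chi_{\pi_*\Lambda}$ is supported on $Z$ and equals $1$ on a dense Zariski-open subset of $Z$. By noetherian induction, $\chi_F$ is an integral linear combination of such functions. We may therefore take $F=\pi_*\Lambda$.

Base change along the zero section gives $0_X^*\theta_\pi=\pi_*e(T^*Y)$. By 5.3.1 and 5.2.1,
$$(CC(F),0_X)=(-1)^{\dim Y}\int_Ye(T^*Y)=\int_Ye(TY)=\chi(Y)=\chi(X,F).\qquad\blacksquare$$

The following consequence is the rigid analogue of a theorem of Franecki and Kapranov [FK].

**5.3.3. Corollary.** *Let $X$ be a smooth proper rigid space with trivial cotangent bundle, for instance an abeloid variety. Then $\chi(X,F)\geq0$ for every perverse sheaf $F$ on $X$.*

*Proof.* Write $T^*X=X\times\mathbf A^n$. For a component $C$ of $SS(F)$, base change and push-forward identify $(C,0_X)$ with the degree of the proper map $C\to\mathbf A^n$. This is a non-negative integer, and $CC(F)$ is effective. ∎

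## References

[AY] T. Abe, H. Yu, *Open Lefschetz formula with coefficients for rigid spaces*, arXiv:2612.36460.

[Be] A. Beilinson, *Constructible sheaves are holonomic*, Selecta Math. 22 (2016).

[Ber] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[BH] B. Bhatt, D. Hansen, *The six functors for Zariski-constructible sheaves in rigid geometry*, Compos. Math. 158 (2022).

[BPR] M. Bilski, A. Parusiński, G. Rond, *Local topological algebraicity of analytic function germs*, J. Algebraic Geom. 26 (2017).

[Du] A. Ducros, *Families of Berkovich spaces*, Astérisque 400 (2018).

[FK] J. Franecki, M. Kapranov, *The Gauss map and a noncompact Riemann–Roch formula for constructible sheaves on semiabelian varieties*, Duke Math. J. 104 (2000).

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

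[Gi] V. Ginsburg, *Characteristic varieties and vanishing cycles*, Invent. Math. 84 (1986).

[Ha] D. Hansen, *Vanishing and comparison theorems in rigid analytic geometry*, Compos. Math. 156 (2020).

[Hu] R. Huber, *Étale cohomology of rigid analytic varieties and adic spaces*, Vieweg, 1996.

[Il] L. Illusie, *Théorie de Brauer et caractéristique d'Euler–Poincaré (d'après P. Deligne)*, Astérisque 82–83 (1981).

[Ke] G. Kennedy, *MacPherson's Chern classes of singular algebraic varieties*, Comm. Algebra 18 (1990).

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[LRZ] S. Li, E. Reinecke, B. Zavyalov, *Relative Poincaré duality in nonarchimedean geometry*, arXiv:2410.08200.

[LZ] Q. Lu, W. Zheng, *Categorical traces and a relative Lefschetz–Verdier formula*, Forum Math. Sigma 10 (2022).

[Ma] D. Massey, *Perverse cohomology and the vanishing index theorem*, Topology Appl. 125 (2002).

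[Mo] T. Mostowski, *Topological equivalence between analytic and algebraic sets*, Bull. Polish Acad. Sci. Math. 32 (1984).

[Po] D. Popescu, *General Néron desingularization and approximation*, Nagoya Math. J. 104 (1986).

[Ra] A. Rai, *Comparison of the two notions of characteristic cycles*, arXiv:2312.09945.

[Sa] T. Saito, *The characteristic cycle and the singular support of a constructible sheaf*, Invent. Math. 207 (2017).

[Sab] C. Sabbah, *Quelques remarques sur la géométrie des espaces conormaux*, Astérisque 130 (1985).

[Se] J.-P. Serre, *Linear representations of finite groups*, Springer, 1977.

[SXY] T. Saito, J. Xiong, E. Yang, *Singular supports, characteristic cycles, and microlocalization of constructible sheaves*, arXiv:2609.06625.

[Te] M. Temkin, *Functorial desingularization of quasi-excellent schemes in characteristic zero: the non-embedded case*, Duke Math. J. 161 (2012).

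[Wa] J. Wang, *A new Fourier transform*, Math. Res. Lett. 22 (2015).

[Z1] T. Zhou, *Vanishing cycles for Zariski-constructible sheaves on rigid analytic varieties*, arXiv:2504.16365.

[Z2] T. Zhou, *A microlocal theory for Zariski-constructible sheaves on rigid analytic varieties*, arXiv:2507.18604, version of August 2026.
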